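\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newcommand{\com}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ZZ}{\mathsf{Z}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Lan}{\Big\langle}
\newcommand{\Ran}{\Big\rangle}

\begin{document}

\title{Gromov-Witten theory of surfaces from sheaves of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Overview}
Let $S$ be a nonsingular projective surface over $\com$ with $H_1(S,\Z)=0$. We assume $S$ carries a holomorphic 2-form whose divisor is a disjoint union of nonsingular connected curves,
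$$K=\sum_\alpha C_\alpha.$$
Examples are the simply connected surfaces of general type with a nonsingular canonical curve, the elliptic surfaces $E(n)$ with $n\geq 2$, and their blow-ups at general points.

For $D_i\in H^2(S)$, the stationary Gromov-Witten invariants of $S$ are
$$\Lan \tau_{k_1}(D_1)\cdots\tau_{k_n}(D_n)\Ran^S_\beta=\int_{[\overline{M}^\bullet_{g,n}(S,\beta)]^{vir}}\prod_{i=1}^n\psi_i^{k_i}\,\text{ev}_i^*(D_i).$$
The domains may be disconnected, but no connected component is contracted. The dimension constraint fixes the genus,
\begin{equation}\label{genus}
g-1=K\cdot\beta+\sum k_i .
\end{equation}

Maulik and Pandharipande \cite[Section 2.5]{MP} speculated that these invariants are related to a descendent Donaldson theory of sheaves. We find the relation and prove it. No single rank is involved: Gromov-Witten theory is the limit of Donaldson theory as the rank $r$ goes to infinity,
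$$Z^{Don}_r\ \sim\ \big|Z^{GW}\big|^2 .$$
The genus is counted by powers of $1/r$, and $c_1/r$ becomes the $B$-field.

\subsection{Donaldson series}\label{dseries}
Fix an ample class $H$ and an algebraic class $c_1$. For $y=(r,c_1,c_2)$, let $\Phi_y$ denote Mochizuki's virtual integral \cite{Moc} over the stack of $H$-semistable sheaves of type $y$ with fixed determinant. If there are no strictly semistable sheaves, $r\Phi_y$ is integration against the usual virtual class. Let
$$\langle P\rangle_{r,c_1}=\sum_{c_2}\Phi_y(P).$$
The descendent of the universal sheaf $\E$ attached to $F\in H^*(S)[x]$ is
$$\ch_F(\E)=\sum_k\int_S F^{(k)}(0)\,\ch_k(\E).$$

Let $\overline{\E}=\E\otimes(\det\E)^{-1/r}$, and let $\mu(\gamma)=-\int_S\gamma\,\ch_2(\overline\E)$ be the Donaldson map. Define polynomials $f_k^\pm$, independent of $r$, by $f^\pm_k(0)=0$ and
$$\frac{df_k^\pm}{dx}=\frac{(-1)^k\,k!}{(2k+1)!\,16^k\sqrt8}\left[\frac{2\mp ix}{4}\,(x^2+4)^{k+\frac12}\right]_{pol},$$
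where the bracket takes the polynomial part at $x=\infty$. Let
$$\sigma_k^\pm(D)=\ch_{Df_k^\pm}(\overline\E).$$
The {\em Donaldson series} is a function of $\omega,t_k^\pm\in H^2(S)$,
$$\mathcal{D}_r(\omega,t)=\Lan\ \sum_{j=0}^{r-1}\Big(\frac{\mu(\pt)}{r}\Big)^j\cdot\exp\Big(\mu(\omega)+\sum_{k,\pm}\sigma_k^\pm(t_k^\pm)\Big)\Ran_{r,c_1}.$$
For $r=2$, the first factor is the one used by Kronheimer and Mrowka.

We will see that $\mathcal{D}_r$ is a finite sum of Gaussians with a common quadratic part. One of them, $\mathcal{D}_r^0$, dominates as $\omega\to\infty$ along $H$. It plays the part of the constant maps, and we divide by it:
$$Z_r^{Don}=\frac{\mathcal{D}_r}{\mathcal{D}_r^0}=\sum_{b\in H_2(S,\mathbb{R})}e^{-\frac{2\pi}{r}\,\omega\cdot b}\ Z_{r,b}(t).$$
The sum is finite. Fix a ball around $0\in H_2(S,\mathbb{R})$ whose closure contains no other integral class. For $\beta\in H_2(S,\Z)$, add the terms $Z_{r,b}$ for which $b-\beta$ lies in the ball. We denote the derivatives of the sum at $t=0$ by
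$$\Lan\sigma_{k_1}^{\epsilon_1}(D_1)\cdots\sigma_{k_n}^{\epsilon_n}(D_n)\Ran^{Don}_{r,\beta},\qquad\epsilon_i=\pm.$$

\subsection{The correspondence}
On the side of maps, take two copies of $S$ with opposite $B$-fields. If $P^+$ and $P^-$ are monomials in descendents $\tau_k^+(D)$ and $\tau_k^-(D)$ respectively, let
$$\big\langle P^+P^-\big\rangle^{GW}_\beta=\sum_{\beta_++\beta_-=\beta}e^{2\pi i\,c_1\cdot(\beta_+-\beta_-)/r}\ \big\langle P^+\big\rangle^S_{\beta_+}\big\langle P^-\big\rangle^S_{\beta_-}.$$
These are the coefficients of $|Z^{GW}|^2$. Let
$$u=\frac{\pi}{\sqrt2\,r}.$$

\begin{Theorem}\label{main}
Fix $\beta$ and the insertions, and define $g$ by \eqref{genus}. As $r\to\infty$, uniformly in $c_1$,
$$\Lan\prod_{i=1}^n\sigma_{k_i}^{\epsilon_i}(D_i)\Ran^{Don}_{r,\beta}=u^{2g-2+n}\left(\Lan\prod_{i=1}^n\tau_{k_i}^{\epsilon_i}(D_i)\Ran^{GW}_\beta+O(u^2)\right).$$
\end{Theorem}

The power of $r$ is the Euler characteristic of the punctured domain. For $c_1=0$ and $t^+=t^-$, the leading terms form the square of the Gromov-Witten partition function. Hence every stationary invariant of $S$, in every genus and degree, is recovered from the limit.

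The corrections are also Gromov-Witten invariants of $S$. Let $\gamma_a$ and $\gamma^a$ be dual bases of $H^2(S)$.

\begin{Theorem}\label{allorders}
There are series $a_k,\,b_{kl}^{\epsilon\delta},\,c_{kl}^{\epsilon\delta}\in u^2\mathbb{Q}[[u^2]]$, independent of $S$, with the following property. Let
\begin{align*}
\mathsf{W}&=\sum a_k\,\tau_k^\epsilon(K)+\sum b_{kl}^{\epsilon\delta}\,\tau_k^\epsilon(\gamma_a)\,\tau_l^\delta(\gamma^a),\\
\widetilde\tau_k^{\,\epsilon}(D)&=\tau_k^\epsilon(D)+\sum c_{kl}^{\epsilon\delta}\,\tau_l^\delta(D).
\end{align*}
For each $\beta$ and all sufficiently large $r$,
$$\Lan\prod_{i=1}^n\sigma_{k_i}^{\epsilon_i}(D_i)\Ran^{Don}_{r,\beta}=u^{2g-2+n}\Lan e^{\mathsf{W}}\prod_{i=1}^n\widetilde\tau_{k_i}^{\,\epsilon_i}(D_i)\Ran^{GW}_\beta,$$
where the series in $u$ on the right converges.
\end{Theorem}

For example, let $S$ be minimal of general type. In the canonical class,
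$$\langle1\rangle^{Don}_{r,K}=(-1)^{\chi(\oh_S)}\cdot2\cos\Big(\frac{2\pi\,c_1\cdot K}{r}\Big)\cdot\Big(2\sin^2\frac{\pi}{2r}\Big)^{K^2}$$
for large $r$. The first factor is Taubes's count of the canonical curve. The second records the two copies of $S$. The third is asymptotic to $u^{2g-2}$ for $g=K^2+1$.

\subsection{Earlier work}
Gross and Taylor \cite{GT} showed that Yang-Mills theory on a curve, for large rank, counts branched covers in two conjugate sectors. Moore \cite[Section 7]{Moo} guessed in 1994 that the large rank asymptotics of the Donaldson invariants of a K\"ahler surface come from a string theory with the surface as target. Ooguri and Vafa \cite{OV} made a related proposal. The string theories suggested there are not ordinary Gromov-Witten theory. The large rank limit of the gauge theory was studied by physical methods in \cite{DS,MM}. I know of no earlier statement of Theorems \ref{main} and \ref{allorders}.

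Mari\~no and Moore \cite{MM} predicted a formula for the Donaldson invariants in rank $r$. Algebraic versions were conjectured in \cite{GK2,Go}, and the rank 2 formula was proven in \cite{GNY}. Algorithms in all ranks are due to Mochizuki \cite{Moc} and Joyce \cite{Joy}.

The Gromov-Witten theory of $S$ localizes to the curves $C_\alpha$ by \cite{LP1,KL1}. The evaluations in degrees 1 and 2 conjectured in \cite{MP} were proven in \cite{KL2}. Lee \cite{Lee} conjectured a formula in all degrees. Giacchetto, Kramer, Lewa\'nski, and Sauvaget \cite{GKLS} proved it for $\mathbb{P}^1$ and reduced the general case to a degeneration formula.

\subsection{Plan}
We evaluate both theories and compare. Section \ref{sheaves} proves the descendent form of the Mari\~no-Moore formula which we need, up to a normalization which cancels in $Z_r^{Don}$. Section \ref{maps} proves Lee's formula. The limit is taken in Section \ref{limit}.

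The correspondence is established here only for stationary descendents. Descendents of the identity class in Gromov-Witten theory, and surfaces with $p_g=0$, are not treated.

\section{Sheaves}\label{sheaves}

\subsection{Rank reduction}
The normal bundle $\theta_\alpha$ of $C_\alpha$ is a theta characteristic, and
$$C_\alpha^2=K\cdot C_\alpha=g(C_\alpha)-1.$$
Let $\varepsilon_\alpha=(-1)^{h^0(\theta_\alpha)}$. For a set $I$ of components, let $C_I=\sum_{\alpha\in I}C_\alpha$ and $\varepsilon_I=\prod_{\alpha\in I}\varepsilon_\alpha$. The Seiberg-Witten invariant of a class $a$ is the sum of the signs $\varepsilon_I$ with $[C_I]=a$, see \cite[Section 6.3]{GK1}.

We use Mochizuki's wall-crossing formula for Bradlow pairs on surfaces with $p_g>0$, \cite[Section 7.5]{Moc}. Let $r\geq2$, $c_1\cdot H>rK\cdot H$, and $0\leq k<\chi(y)$. For every polynomial $P$ in the descendents,
\begin{equation}\label{moch}
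\delta_{k,0}\,\Phi_y(P)=\Res_m\ (-m)^{\chi(y)-1-k}\sum_{I,n}\varepsilon_I\int_{C_I^{[n]}}\Phi_{y'}\Big(P(\E_1\oplus\E_2)\cdot\mathsf{N}\Big).
\end{equation}
Here $m$ is an equivariant parameter, and $\Res_m$ is the coefficient of $1/m$. The sheaves are
$$\E_1=\mathcal{I}_Z(C_I)\,e^m,\qquad\E_2=\E'\,e^{-m/(r-1)},$$
where $Z\subset C_I$ has length $n$ and $\E'$ is the universal sheaf of the complementary type $y'$, of rank $r-1$. Finally,
$$\mathsf{N}=e\big(\RHom(\E_2,\E_1)\big)\cdot e\big(\RHom(\E_1-\oh e^m,\E_2)\big).$$

In \cite{Moc}, the left side of \eqref{moch} appears as an integral over pairs with small stability parameter. These form a virtual projective bundle of relative dimension $\chi(y)-1$, and the integrand contains the power $\chi(y)-1-k$ of the hyperplane class. If there are strictly semistable sheaves, Mochizuki reduces to this situation by adding a second section, which produces no wall terms when $p_g>0$. On the right, we have replaced the Euler class of $\oh(C_I)^{[n]}$ on $S^{[n]}$ by its zero locus $C_I^{[n]}$. The iterated form of the case $k=0$ is recalled in \cite[Theorem 2.1]{GK2}. The vanishing for $k>0$ will be essential for us.

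The virtual dimension satisfies
\begin{equation}\label{vd}
\text{vd}(y)=c_1^2-rK\cdot c_1-2r\chi(y)+(r^2+1)\chi(\oh_S).
\end{equation}

\subsection{The spectral curve}\label{spectral}
The induction on the rank requires all descendents. Write
$$F=T+f+g\cdot\pt,\qquad f\in H^2(S)[x].$$
The coefficients of $f$ and $g$ are formal variables, and we call their descendents {\em stationary}. The coefficients of $T$ lie in the maximal ideal $\mathfrak m$ of a local Artin $\com$-algebra $R$. Let $W=T''$.

We substitute
$$x=x_0+\Lambda(z+z^{-1})$$
and write $h^*(z)=h(1/z)$. If $h=h^*$, we expand
$$h=h_++h_0+h_+^*,\qquad h_+=\sum_{k\geq1}h_kz^k.$$
Let $(h,\tilde h)=\sum_{k\geq1}k\,h_k\tilde h_k$. For $H^2(S)$-valued series, the intersection pairing is understood. We will often use
$$\big(h,\log(1-bz)\big)=-h_+(b).$$

For a further parameter $\zeta$, let
$$Y=\Lambda^rz^r(1-\zeta/z)\,e^{-W_+^*}.$$
By Hensel's lemma, there is a unique factorization
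\begin{equation}\label{factor}
Y-Y^*=\Lambda^re^{(W_0-W)/2}\,(z-z^{-1})\prod_{j=1}^{r-1}\big(z+z^{-1}-b_j-b_j^{-1}\big)\cdot e^{\nu},
\end{equation}
where $\nu=\nu^*$ is a Laurent polynomial with nilpotent coefficients. A {\em sector} $B=\{b_1,\ldots,b_{r-1}\}$ is a choice of one root from each pair $b_j^{\pm1}$. Let
\begin{align*}
\Psi_B&=\tfrac12\log(1-z^2)+\sum_j\log(1-b_jz)+\nu_+,& O_B&=\prod_j\Lambda(b_j-b_j^{-1}),\\
V_B&=\prod_{i\leq j}(1-b_ib_j)\prod_je^{\nu_+(b_j)},& A_B&=\frac{\Lambda^{r-1}e^{\nu_0+W_0/2}}{b_1\cdots b_{r-1}}.
\end{align*}
Given one sector for each component, $\mathbf{B}=(B_\alpha)$, let $\Psi=\sum C_\alpha\Psi_{B_\alpha}$ and
\begin{multline}\label{state}
\ZZ_{\mathbf B}=(-\Lambda^2)^{-c_1(c_1-K)/2}\prod_\alpha O_{B_\alpha}^{h^0(\theta_\alpha)}A_{B_\alpha}^{c_1\cdot C_\alpha}V_{B_\alpha}^{C_\alpha^2}\\
\cdot\exp\Big(U(g)+c_1\cdot f'_0-(f',\Psi)-\tfrac12(f',f')\Big).
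\end{multline}
Primes denote $d/dx$, and
$$U(g)=\Res_x\,g\,\partial_x\log Y=rg_0+(g,W)+g_+(\zeta).$$

Let $\ZZ(f,g;c_1)=\sum_{\mathbf B}\ZZ_{\mathbf B}$. The sum is invariant under permuting and inverting the roots, and under a simultaneous change of the signs of $\Lambda$ and $\zeta$. Its Taylor coefficients in $f$ and $g$ are therefore rational functions of
$$x_0,\qquad L=\Lambda^2,\qquad\xi=\Lambda\zeta.$$

A {\em vacuum} of rank $r$ is a solution $(x_0,L)\in R^2$ of
\begin{equation}\label{vac}
(-L)^re^{W_0}=1,\qquad rx_0+\Lambda W_1=0,
\end{equation}
taken together with $\xi=0$. There are $r$ vacua.

\begin{Theorem}\label{don}
There are constants $G_{\mathsf o}\in R$, independent of $f$, $g$, and $c_1$, for which
$$\big\langle\exp\ch_F(\E)\big\rangle_{r,c_1}=\sum_{\text{\rm vacua }\mathsf o}G_{\mathsf o}\cdot\ZZ(f,g;c_1)\big|_{\mathsf o}\,.$$
\end{Theorem}

We record three observations before the proof.

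(i) At each vacuum, some Taylor coefficient of $\ZZ$ is a unit of $R$. Modulo $\mathfrak m$, the roots are $e^{\pm\pi ij/r}$, and the prefactors in \eqref{state} are nonzero. For $f=sHx^2/2$, the term in which all roots lie in the upper half plane has an exponent in $s$ shared by no other term. Since $U(x^2/2)\equiv rL$ separates the vacua, the constants $G_{\mathsf o}$ are unique. They are thus power series in the coefficients of $T$.

(ii) If $\Phi_y$ is weighted by $q^{-\chi(y)}$, the theorem holds with $1$ replaced by $q$ in \eqref{vac}. This follows by rescaling $x$ by $q^{1/2r}$: the degree of the prefactor of \eqref{state} in $\Lambda$ is $rK\cdot c_1-c_1^2$ plus a constant, in agreement with \eqref{vd}.

(iii) Adding constants $\kappa_0,\kappa_1,\kappa_2$ to $W,f',g$ multiplies the term $y$ by
$$\exp\big(\kappa_0(\chi(y)+\tfrac12K\cdot c_1-r\chi(\oh_S))+\kappa_1\cdot c_1+r\kappa_2\big).$$
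The right side transforms in the same way, up to a change of $G_{\mathsf o}$. We may therefore apply the theorem over a complete valued field, with any $q$ and any such constants. The requirement is that the other coefficients of $F$, after the rescaling, are topologically nilpotent and tend to $0$.

\subsection{Rank 1}
Let $c_1=0$. Weight $S^{[n]}$ by $q^n\exp\ch_F(\mathcal I)$, and let $\mathbb{E}$ denote the normalized expectation. Let
$$\mathcal{Y}(x)=x\exp\Big(-\sum_{k\geq2}(k-1)!\,\ch_k(\mathcal I)\,x^{-k}\Big).$$
Then $\mathbb{E}\,\mathcal Y$ is an $H^*(S)$-valued series. We work modulo $H^4(S)$.

On the nested Hilbert scheme $S^{[n,n+1]}$, let $\ell$ be the Chern class of the line $I_n/I_{n+1}$. We have
$$\ch_F(\mathcal I_{n+1})=\ch_F(\mathcal I_n)-F''(\ell+K/2).$$
The nested scheme parameterizes quotient lines of the fibers of $\mathcal I_n$, and also lines in $\text{Tor}_1(I_{n+1},\oh_p)$, see \cite{EGL}. The push-forwards of $\ell^k$ to $S^{[n]}\times S$ and $S^{[n+1]}\times S$ are hence $\Res_x x^k/\mathcal Y(x)$ and $\Res_x x^k\mathcal Y(x+K)$. We conclude that
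\begin{equation}\label{loop}
\mathbb{E}\,\mathcal Y(x+K)-q\,e^{-F''(x+K/2)}\ \mathbb{E}\,\mathcal Y(x)^{-1}
\end{equation}
has no negative powers of $x$. This is the simplest of Nekrasov's equations \cite{Nek}.

By the recursion and multiplicativity of \cite{EGL}, the logarithm of the partition function is the integral over $S$ of a universal series in the coefficients of $F$ and the Chern classes of $S$. The $j^{th}$ cumulant of $\log\mathcal Y$ is therefore divisible by $c_2(S)^{j-1}$. So
$$\mathbb{E}\,\mathcal Y^{\pm1}=\mathbf{Y}^{\pm1},\qquad\mathbf{Y}=\exp\mathbb{E}\log\mathcal Y=x+O(1/x),$$
and \eqref{loop} determines $\mathbf Y$ order by order in $q$.

There is a single, empty, sector, and $\Psi=K\Psi_\emptyset$. We claim that, at the vacuum,
$$\mathbf Y=Y(1+\eta),\qquad\eta=-\partial_x(f'_++\Psi)^*.$$
The right side is a power series in $q$ of the form $x+O(1/x)$ by \eqref{vac}. Since $YY^*=-qe^{-W}$, the $H^0$ part of \eqref{loop} becomes $Y+Y^*$, a polynomial in $x$. The $H^2$ part becomes
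$$E=(Y-Y^*)\eta+K\partial_xY-Y^*(f''+KW'/2).$$
By \eqref{factor},
$$\eta+\eta^*=-f''-K\partial_x\log(Y-Y^*)-KW'/2,$$
so $E=E^*$. Away from $z=0,\infty$, the function $E$ has at most simple poles at $z=\pm1$. The symmetry excludes these. Hence $E$ is a polynomial in $x$, and the claim is proven.

The derivative of the logarithm of the partition function in the direction $\gamma h(x)$ is $\int_S\gamma\Res_xh\,\partial_x\log\mathbf Y$. We obtain $U(h)$ for $\gamma=\pt$ and $-\gamma\cdot(h',f'+\Psi)$ for $\gamma\in H^2(S)$. Theorem \ref{don} follows for $c_1=0$.

For general $c_1$, set $q=1$ and replace $F(x)$ by $F(x+c_1)$. The exponent changes by
$$c_1\cdot f_0'+\tfrac12c_1^2\,W_0-(K\cdot c_1)(W,\Psi_\emptyset).$$
The result agrees with \eqref{state} provided $\nu_0+(W,\Psi_\emptyset)=0$. The latter is an identity of power series in the $W_k$, which we may take to be small and real. Then $\tilde z=z\exp\frac12(W_+-W_+^*)$ reparameterizes the unit circle. The mean of
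$$\log|\tilde z-\tilde z^{-1}|=\Psi_\emptyset+\nu_0+\Psi_\emptyset^*$$
with respect to $d\log\tilde z$ is $0$, and is also $\nu_0+(W,\Psi_\emptyset)$. \qed

\subsection{The wall terms}
Let $r\geq2$, and assume Theorem \ref{don} in rank $r-1$. Let $\X$ be the affine curve over $R$ with coordinates $x_0,L,\xi$ and equations
\begin{equation}\label{curve}
(-1)^rL^{r-1}(L+x_0\xi+\xi^2)\,e^{W_0}=1,\qquad rx_0+\xi+\Lambda W_1=0.
\end{equation}
The function
$$v=\frac{1}{x(\zeta)}=(-1)^r\xi L^{r-1}e^{W_0}$$
is regular on $\X$. Its zeros are the vacua of rank $r$.

For a polynomial $P$ in the stationary descendents, let
$$\mathsf I(P;c_1)=\sum_{c_2,I,n}(-m)^{\chi(y)}\varepsilon_I\int_{C_I^{[n]}}\Phi_{y'}\Big(\big(e^{\ch_T}P\big)(\E_1\oplus\E_2)\cdot\mathsf N\Big).$$
An insertion of degree $d$ contributes a multiple of $m^{d-\text{vd}(y)}$. Hence $\mathsf I$ is a Laurent series in $1/m$. Let $\mathbb K$ be the completed field of Puiseux series in $1/m$.

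\begin{Proposition}\label{wall}
There are points $\mathsf x_i\in\X(R\otimes\mathbb K)$ with $v=1/m$ and constants $G_i\in R\otimes\mathbb K$, independent of $f,g,c_1$, for which
$$\mathsf I(\exp\ch_{f+g\cdot\pt};c_1)=\sum_iG_i\cdot\ZZ(f,g;c_1)\big|_{\mathsf x_i}.$$
\end{Proposition}

\begin{proof}
We mark the data of rank $r-1$ with tildes, and let $x$ stand for the equivariant Chern roots of $\E_2$.

\vspace{6pt}
\noindent{\em The term $I=\emptyset$.} Here $\E_1=\oh e^m$ contributes $e^{g(m)}(-m)^{\chi(\oh_S)}$. By Grothendieck-Riemann-Roch, $\mathsf N$ is the exponential of a descendent of $\E_2$. We must apply Theorem \ref{don} to $\E_2$ with $q=-1/m$ and
\begin{gather*}
\widetilde W=W+\log(m-x),\qquad\tilde f'=f'+\tfrac12K\log(m-x),\\
\tilde g=g+\chi(\oh_S)\log(m-x).
\end{gather*}
Since $\Lambda^{2r-2}$ has order $m^{-2}$, observation (iii) applies.

Let $\zeta$ be the large solution of $x(\zeta)=m$, and let $l=\log(1-z/\zeta)$. Then
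$$\log(m-x)=l+\log\xi+l^*.$$
The vacuum equations for $\E_2$ read
$$(-L)^{r-1}\xi e^{W_0}=-\frac1m,\qquad(r-1)x_0+m+\Lambda W_1-\frac{\Lambda}{\zeta}=0.$$
Since $m=x_0+\xi+L/\xi$, these are the equations \eqref{curve}. The vacua of rank $r-1$ provide the points $\mathsf x_i$. We fix one.

We have $\widetilde Y=Y/(x-m)$. Exactly one of the roots $b_j^{\pm1}$ in \eqref{factor} is large. We call it $b$. It is close to $\zeta$, and the other $r-2$ pairs are the roots for rank $r-1$. Comparison of the two factorizations gives
$$\tilde\nu_0=\nu_0+\log(b/\zeta),\qquad\tilde\nu_+=\nu_++\log(1-z/b)-l/2.$$
For a sector $B'$ of rank $r-1$, let $B=B'\cup\{1/b\}$. Then
\begin{gather*}
\widetilde\Psi_{B'}=\Psi_B-l/2,\qquad\widetilde A_{B'}=\xi^{-1/2}A_B,\qquad\widetilde U(g)+g(m)=U(g),\\
\widetilde O_{B'}\propto O_B,\qquad\widetilde V_{B'}\propto V_B\prod_{b'\in B'}(1-b'/\zeta)^{-1/2},
\end{gather*}
with factors of proportionality independent of $B'$. The powers of $\xi$ cancel against $\exp(c_1\cdot(\tilde f_0'-f_0'))$. Also, $\tilde f'_++\widetilde\Psi=f'_++\Psi$, and
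\begin{multline*}
-(\tilde f',\widetilde\Psi)-\tfrac12(\tilde f',\tilde f')=\\
-(f',\Psi)-\tfrac12(f',f')+\tfrac12\sum_\alpha C_\alpha^2\,\Psi_{B_\alpha}(1/\zeta)+\tfrac18K^2(l,l).
\end{multline*}
The third term on the right cancels the factors $(1-b'/\zeta)^{-1/2}$. Up to a constant $G_i$, the term $I=\emptyset$ is therefore the sum of those $\ZZ_{\mathbf B}$ for which every $B_\alpha$ contains $1/b$.

\vspace{6pt}
\noindent{\em The other terms.} Fix the sectors $B_\alpha'$. We will show that the term $I$ is obtained from the term $\emptyset$ by replacing $1/b$ by $b$ in $B_\alpha$ for each $\alpha\in I$. The proposition then follows.

The components are disjoint, so the ratio of the two terms is a product over $\alpha\in I$. It suffices to treat one component $C=C_\alpha$. Let $B=B_\alpha$ and $\delta=C^2$.

The class $Q=\E_1-\oh e^m$ is represented by the line bundle $\theta_\alpha(-Z)e^m$ on $C$. Let $h$ and $\Theta$ be the point and theta classes on $C^{[n]}$, and let $\mathsf y=m-h$. Since $H^3(S)=0$,
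$$\ch(Q)=e^{\mathsf y}\big(C+(\delta/2-n-\Theta)\,\pt\big).$$
In terms of the operator $\varpi=\delta/2-n-\Theta\,\partial_{\mathsf y}$,
$$\ch_F(Q)=C\cdot f'(\mathsf y)+\varpi\,W(\mathsf y).$$
By Serre duality, the new factor in $\mathsf N$ is
$$(-1)^{c_1\cdot C-\delta+(r-1)(\delta-n)}\ e\big(\RHom(\E_2,Q+Q\otimes K)\big).$$
The Euler class adds $-2C\log(\mathsf y-x)$ to $\tilde f'$ and $2\varpi\log(\mathsf y-x)$ to $\tilde g$. The first Chern class of $\E_2$ becomes $c_1-C$, and $\chi(\E_1)$ drops by $n$.

Since $\widetilde U(\log(\mathsf y-x))=\log\widetilde Y|_{x=\mathsf y}$, the dependence of the ratio on $n$ and $\Theta$ is
$$\Omega^{-n}\exp(\Theta\,\partial_h\log\Omega),\qquad\Omega=(-1)^r\,m\,e^W\widetilde Y^2\big|_{x=\mathsf y}.$$
The vacuum equation gives $\Omega=w/h$, where $w=Y/Y^*$ is evaluated at $x=\mathsf y$. Recall $\int_{C^{[n]}}h^{n-k}\Theta^k/k!=\binom{\delta+1}{k}$. For every series $\Gamma(h)$ which occurs,
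\begin{align*}
\sum_n\int_{C^{[n]}}\Gamma\,\Omega^{-n}e^{\Theta\,\partial_h\log\Omega}&=\sum_n\Res_{h=0}\frac{dw}{w^{n+1}}\ \Gamma\cdot(h\,\partial_h\log w)^\delta\\
&=\Gamma\cdot(h\,\partial_h\log w)^\delta\,\big|_{w=1}.
\end{align*}
This use of Lagrange inversion is familiar from Quot schemes \cite{OP}. The sum converges since $1/\Omega$ is small, and the solution of $w=1$ which it selects is $z=b$.

We list the factors of the ratio at $z=b$.
\begin{enumerate}
\item[(a)] The signs and $\ch_f(Q)$ give
$$\varepsilon_\alpha(-1)^{c_1\cdot C+r\delta}\exp\big(C\cdot(f'_+(b)+f'_0+f'_+(1/b))\big).$$
\item[(b)] The term $\delta/2$ of $\varpi$ and the Jacobian give $\big(e^{W/2}\,\partial_x(Y-Y^*)\big)^\delta$. By \eqref{factor}, this is the $\delta^{th}$ power of
$$(-1)^rA_B\,(1-b^{-2})\,e^{\nu_+(b)+\nu_+(1/b)}\prod_{b'\in B'}(1-bb')(1-b'/b).$$
\item[(c)] The changes in $c_1$ and $\tilde f_0'$ give
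$$(-L)^{c_1\cdot C-\delta}\,A_B^{-\delta}\,(\Lambda b)^{-2(c_1\cdot C-\delta)}\,e^{-C\cdot f_0'}.$$
\item[(d)] The change $-2C\log(1-z/b)$ in $\tilde f'_+$ gives $e^{-2C\cdot f'_+(1/b)}$ times the $\delta^{th}$ power of
$$e^{-2\Psi_B(1/b)}(1-b^{-2})^2=\frac{e^{-2\nu_+(1/b)}}{(1-b^{-2})\prod_{b'\in B'}(1-b'/b)^2}.$$
\end{enumerate}
The product is
$$\varepsilon_\alpha\,b^{-2c_1\cdot C}\left(-b^2\,e^{\nu_+(b)-\nu_+(1/b)}\prod_{b'\in B'}\frac{1-bb'}{1-b'/b}\right)^{\delta}e^{C\cdot(f'_+(b)-f'_+(1/b))}.$$
These four factors are the changes in the $O$, $A$, $V$, and exponential factors of \eqref{state} when $1/b$ is replaced by $b$.
\end{proof}

\subsection{Specialization}
The points $\mathsf x_i$ lie near $\zeta=\infty$, and the vacua of rank $r$ lie at $\zeta=0$. The passage between the two resembles the motion of a flavor through a cut in \cite{CSW}. We will make the passage algebraically, by the vanishing in \eqref{moch}. The constants $G_i$ are never needed.

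Let $\mathcal A$ be the semi-local ring of $\X$ at the vacua. Differentiation in $f$ and $g$ defines
$$\ZZ(P;c_1)\in\mathcal A$$
for each polynomial $P$ in the stationary descendents. Modulo $\mathfrak m$, the curve $\X$ is
$$L^{r-1}\Big(L+\frac{r-1}{r}\,\xi^2\Big)=(-1)^r,$$
which is irreducible. Since $v(\mathsf x_i)$ is transcendental, elements of $\mathcal A$ can be evaluated at $\mathsf x_i$. Insertion of $\mathsf p=\ch_{\pt\cdot x^2/2}(\E)$ multiplies $\ZZ$ by
$$p=U(x^2/2)\equiv rL+\frac{r-1}{2r}\,\xi^2\pmod{\mathfrak m}.$$

\begin{Lemma}\label{gen}
Every element of $\mathcal A$ is a quotient $a(v,p)/\mathsf d(v,p)$ of polynomials over $R$ with $\mathsf d(0,p)=1$.
\end{Lemma}

\begin{proof}
Modulo $\mathfrak m$, we have $L^{r-1}(2p-(2r-1)L)=(-1)^r$. So $\oh(\X)$ is finite over $R[v,p]$. The quotient $\oh(\X)/(v)$ is the product of copies of $R$ indexed by the vacua, and it is generated by $p$. After $1+vR[v,p]$ is inverted, $v$ lies in the Jacobson radical. Now apply Nakayama's lemma.
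\end{proof}

\begin{Lemma}\label{twist}
Let $D$ be a divisor class. At a vacuum, replacing $F(x)$ by $F(x-D)$ and $c_1$ by $c_1+rD$ multiplies $\ZZ$ by a unit independent of $f,g,c_1$.
\end{Lemma}

\begin{proof}
The substitution is
$$f'\mapsto f'-DW,\qquad g\mapsto g-D\cdot f'+\tfrac12D^2W.$$
The new terms which involve $f$ cancel by the formula for $U$. Those which involve $c_1$ give $((-L)^re^{W_0})^{-c_1\cdot D}=1$. The remaining dependence on the sectors is through powers of $b_j^re^{W_+(b_j)}$. These are invariant under $b_j\mapsto1/b_j$ since $Y(b_j)=Y(1/b_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{don}]
Abbreviate $[P]_{c_1}=\langle e^{\ch_T}P\rangle_{r,c_1}$. Twisting the sheaves by $\oh(jH)$ gives
$$[P]_{c_1}=[P_j]_{c_1+rjH},$$
where $e^{\ch_T}P_j$ is obtained from $e^{\ch_T}P$ by $x\mapsto x-jH$. The polynomials $P_j$ are stationary and of bounded degree. The class $\mathsf p$ is unchanged by twisting.

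Fix two pairs $(P,c_1)$ and $(P',c_1')$. Suppose $a_j$ and $a_j'$ are polynomials of degree $O(j)$ satisfying
\begin{equation}\label{rel}
a_j'(v,p)\,\ZZ(P_j;c_1+rjH)=a_j(v,p)\,\ZZ(P_j';c_1'+rjH)
\end{equation}
in $\mathcal A$. We claim that, for large $j$,
\begin{equation}\label{con}
\big[a_j'(0,\mathsf p)\,P\big]_{c_1}=\big[a_j(0,\mathsf p)\,P'\big]_{c_1'}.
\end{equation}
By Proposition \ref{wall}, relation \eqref{rel} remains true when $\ZZ$, $v$, and $p$ are replaced by $\mathsf I$, $1/m$, and the insertion $\mathsf p$. Take the coefficient of $m^0$. For a monomial $v^kp^l$, only types with $\text{vd}(y)=O(j)$ contribute. By \eqref{vd}, $\chi(y)$ then grows like $j^2$ and exceeds $k$. So \eqref{moch} applies, and only the monomials with $k=0$ survive. The claim is proven.

Let $p_{\mathsf o}$ be the value of $p$ at the vacuum $\mathsf o$, and let $\Pi(p)=\prod_{\mathsf o}(p-p_{\mathsf o})$. Since $\Pi(p)\in v\mathcal A$, Lemma \ref{gen} gives a relation $\mathsf d\,\Pi-va=0$. By the claim with $a_j'=\mathsf d\,\Pi-va$ and $a_j=0$,
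$$[\Pi(\mathsf p)P]_{c_1}=0$$
for all $P$ and $c_1$. Let $e_{\mathsf o}(p)$ represent the idempotents of $R[p]/(\Pi)$.

Next, consider the sequence
\begin{equation}\label{seq}
(-L)^{rjH\cdot(rjH-K)/2}\ \ZZ(P_j;c_1+rjH).
\end{equation}
By \eqref{state}, the contribution of $\mathbf B$ is a polynomial in $j$ times the $j^{th}$ power of
$$(-L)^{-rH\cdot c_1}\prod_\alpha A_{B_\alpha}^{rH\cdot C_\alpha}.$$
So \eqref{seq} satisfies a linear recursion in $j$ with constant coefficients in $\mathcal A$. It is therefore a polynomial of degree $O(j)$ in finitely many fixed elements of $\mathcal A$. The same holds for $(P',c_1')$. By Lemma \ref{gen}, the two sequences can be written as $a_j/\mathsf d_j$ and $a'_j/\mathsf d_j$, with all degrees $O(j)$ and $\mathsf d_j(0,p)=1$.

Relation \eqref{rel} holds for these numerators. We multiply it by $e_{\mathsf o}(p)$ and apply \eqref{con} and Lemma \ref{twist}:
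$$\ZZ(P';c_1')\big|_{\mathsf o}\cdot[e_{\mathsf o}(\mathsf p)P]_{c_1}=\ZZ(P;c_1)\big|_{\mathsf o}\cdot[e_{\mathsf o}(\mathsf p)P']_{c_1'}.$$
By observation (i), we can choose $(P',c_1')$ so that the first factor is a unit. Then $[e_{\mathsf o}(\mathsf p)P]_{c_1}=G_{\mathsf o}\,\ZZ(P;c_1)|_{\mathsf o}$ for all $P$ and $c_1$. Summing over the vacua completes the induction.
\end{proof}

\subsection{The Donaldson series}
Let $T=0$.

\begin{Lemma}
The constants $G_{\mathsf o}$ are nonzero.
\end{Lemma}

\begin{proof}
Take $c_1=0$ and $c_2$ large with $\chi(y)$ prime to $r$. There are no strictly semistable sheaves. The moduli space is irreducible of the expected dimension, and its general point is a slope stable bundle \cite[Chapter 9]{HL}. The class $\mu(H)$ is nef and big \cite[Section 8.2]{HL}, so its top power is positive. Hence some $G_{\mathsf o}$ is nonzero.

Since $\text{vd}(y)$ is constant modulo $2r$, rescaling by a $2r^{th}$ root of unity multiplies the left side of Theorem \ref{don} by a constant. These rescalings permute the vacua transitively.
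\end{proof}

At a vacuum, $\mu(\pt)$ acts as $-rL$. The first factor in $\mathcal D_r$ therefore selects $L=-1$. We take $\Lambda=i$. The roots are $e^{\pm i\phi_j}$ with
$$\phi_j=\pi j/r,\qquad1\leq j\leq r-1.$$
We label a sector by the set $J$ of those $j$ for which $e^{-i\phi_j}$ is chosen. Let $s_k=\sin(\pi k/2r)$, and let
\begin{align}
\mathsf V_J&=\prod_{j\in J,\ k\notin J}\frac{s_{|j-k|}}{s_{j+k}},\nonumber\\
\mathsf s_k^\pm(j)&=\frac{(-1)^k\,k!}{(2k+1)!\,16^k\sqrt8}\cdot\frac{1\pm\cos\phi_j}{2}\,(2\sin\phi_j)^{2k+1}.\label{sval}
\end{align}

\begin{Corollary}\label{dform}
The series $\mathcal D_r$ has the form stated in Section \ref{dseries}, and
\begin{multline*}
Z_r^{Don}=\prod_\alpha\ \sum_{J\subset\{1,\ldots,r-1\}}\varepsilon_\alpha^{|J|}\ \mathsf V_J^{C_\alpha^2}\\
\cdot\prod_{j\in J}\exp\Big(C_\alpha\cdot\Big(2i\phi_j\,c_1-2\sin\phi_j\,\omega+\sum_{k,\pm}\mathsf s_k^\pm(j)\,t_k^\pm\Big)\Big).
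\end{multline*}
\end{Corollary}

\begin{proof}
Passing from $\E$ to $\overline\E$ changes only $g$, which affects all sectors equally. We divide \eqref{state} by the term in which all $J$ are empty. The factors $O$ and $A$ give the sign and the phase. In $V$, use
$$1-e^{i\phi}=-2ie^{i\phi/2}\sin(\phi/2).$$
The exponentials contribute $(-1)^{\sum_{j\in J}j}$ to the ratio, and exactly $\sum_{j\in J}j$ of the sines are negative. The ratio is therefore $\mathsf V_J$.

Each $j\in J$ adds $C_\alpha\cdot(f'_+-f_+'^*)$, evaluated at $z=e^{-i\phi_j}$, to the exponent. We have $\sqrt{x^2+4}=\Lambda(z-z^{-1})$. So, if $h$ is a polynomial and $f'$ is the polynomial part of $h(x)\sqrt{x^2+4}$, then
$$f'_+-f_+'^*=h(x)\sqrt{x^2+4}.$$
At $z=e^{-i\phi_j}$, the value is $h(2i\cos\phi_j)\cdot2\sin\phi_j$. Finally, $\sin\phi_j>0$, so the term by which we divided is the dominant one.
\end{proof}

\section{Maps}\label{maps}

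\subsection{Strict partitions}
For a partition $\lambda$ with distinct parts, let
\begin{align*}
w_\lambda&=\frac{2^{|\lambda|-\ell(\lambda)}}{\prod_i(\lambda_i!)^2}\prod_{i<j}\Big(\frac{\lambda_i-\lambda_j}{\lambda_i+\lambda_j}\Big)^2,\\
\mathbf p_k(\lambda)&=\frac{k!}{(-2)^k(2k+1)!}\sum_i\lambda_i^{2k+1}.
\end{align*}

\begin{Theorem}\label{gw}
The invariant $\big\langle\prod_i\tau_{k_i}(D_i)\big\rangle^S_\beta$ equals
$$\sum_{(\lambda^\alpha)}\ \prod_\alpha\varepsilon_\alpha^{\ell(\lambda^\alpha)}\,w_{\lambda^\alpha}^{-C_\alpha^2}\ \prod_i\sum_\alpha(D_i\cdot C_\alpha)\,\mathbf p_{k_i}(\lambda^\alpha),$$
where the sum is over tuples of strict partitions with $\sum|\lambda^\alpha|\,C_\alpha=\beta$.
\end{Theorem}

By \cite{LP1,KL1,KL2}, the partition function of $S$ is the product of the local partition functions of the pairs $(C_\alpha,\theta_\alpha)$. The local theory of $(C,\theta)$ is defined by cosection localization on the total space of $\theta$. We must prove
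\begin{equation}\label{local}
\Lan\prod_{i=1}^n\tau_{k_i}(\pt)\Ran_d^{C,\theta}=\sum_{|\lambda|=d}\varepsilon^{\ell(\lambda)}\,w_\lambda^{1-g(C)}\prod_{i=1}^n\mathbf p_{k_i}(\lambda),
\end{equation}
where $\varepsilon=(-1)^{h^0(\theta)}$. We use two known results.

First, \eqref{local} holds for $C=\mathbb P^1$ by \cite[Sections 1.3 and 1.4]{GKLS}.

Second, let $\mu^1,\ldots,\mu^n$ be partitions of $d$ into odd parts. The spin Hurwitz number $H_d^{C,\theta}(\mu^1,\ldots,\mu^n)$ counts possibly disconnected covers with these profiles, each signed by the parity of the induced theta characteristic. By \cite{Gun},
\begin{equation}\label{gun}
H_d^{C,\theta}(\mu^1,\ldots,\mu^n)=\sum_{|\lambda|=d}\varepsilon^{\ell(\lambda)}\,w_\lambda^{1-g(C)}\prod_{i=1}^n\mathbf f_{\mu^i}(\lambda),
\end{equation}
for functions $\mathbf f_\mu$ on strict partitions which do not depend on $(C,\theta)$.

\subsection{The obstruction class}
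We use a finite dimensional form of the real obstruction bundle of Lee and Parker \cite{LP2}.

Let $\pi:\Sigma\to M$ be a family of twisted nodal curves with a line bundle $N$ and a map $\varphi:N^2\to\omega_\pi$. On each fiber, $\varphi$ defines a pairing
$$H^0(N)\otimes H^1(N)\to\com.$$
We assume that no nonzero section pairs trivially with all of $H^1(N)$. Represent $R\pi_*N$ by $s:E^0\to E^1$. A continuous linear map $\varsigma:E^0\to(E^1)^\vee$ is {\em admissible} if it induces twice the pairing and satisfies $\varsigma(e)(se)=0$.

Admissible maps exist locally. Take $E^0=\pi_*N(A)$ and $E^1=\pi_*N(A)|_A$ for a sufficiently ample divisor $A$. Let $\iota$ be a linear lift of principal parts to germs, and let
\begin{equation}\label{adm}
\varsigma(e)(e')=\Res_A\,\varphi(2e\cdot\iota e'-\iota se\cdot\iota e').
\end{equation}
Then $\varsigma(e)(se)=\Res_A\varphi(e^2)$ vanishes by the residue theorem. The conditions are convex, so admissible maps exist globally and are unique up to homotopy.

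Choose a Hermitian metric, and let $\overline{\varsigma(e)}\in E^1$ be dual to $\varsigma(e)$. It is orthogonal to $se$. Hence the real linear map
$$E^0\to E^1,\qquad e\mapsto se+\overline{\varsigma(e)}$$
is injective. Let $\mathsf e(N)\in H^{-2\chi(N)}(M,\mathbb{Q})$ be the Euler class of its oriented cokernel. The class is independent of the choices, commutes with base change, and is multiplicative in direct sums. For a theta characteristic on a single curve, it is $(-1)^{h^0(N)}$.

On $\overline M^\bullet_{g,n}(C,d)$, take $N=f^*\theta$ and $\varphi=df$. By Serre duality, a section which pairs trivially vanishes on every component not contracted by $f$. It then vanishes everywhere, so our assumption holds. The maps to the total space of $\theta$ form the zero locus of $s$ in $E^0$, and $\varsigma$ is the cosection on the relative obstruction sheaf. The localized virtual pull-back formula \cite[Section 2]{CKL} and the topological description of the localized Gysin map \cite[Appendix]{KL1} give
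$$[\overline M^\bullet_{g,n}(C,d)]^{loc}=\mathsf e(f^*\theta)\cap[\overline M^\bullet_{g,n}(C,d)]^{vir}.$$

The idea of the following lemma comes from Polishchuk's proof of Ramond vanishing for Witten's class \cite{Pol}.

\begin{Lemma}\label{flip}
Suppose $\Sigma$ has a distinguished node at which $\varphi$ is an isomorphism and the stabilizer acts trivially on $N$. Let $N^-$ be obtained by changing the sign of the gluing of $N$ there. Then
$$\mathsf e(N^-)=-\mathsf e(N).$$
\end{Lemma}

\begin{proof}
Let $\mathcal L$ be the fiber of $N$ at the node. The residue on one branch trivializes $\mathcal L^2$, so $\mathcal L$ has a real structure. Let $\tilde s:E^0\to\widetilde E^1$ compute the cohomology on the partial normalization, and let $e_1,e_2\in\mathcal L$ be the values of $e\in E^0$ on the two branches. Formula \eqref{adm} now gives a map $\tilde\varsigma$ with
$$\tilde\varsigma(e)(\tilde se)=e_2^2-e_1^2.$$
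For the two gluings, take $E^1=\widetilde E^1\oplus\mathcal L$ and
$$s(e)=(\tilde se,\,e_1\mp e_2),\qquad\varsigma(e)=(\tilde\varsigma(e),\,e_1\pm e_2).$$
The two real linear maps differ only in their $\mathcal L$ components, which are
$$2\,\text{Re}(e_1)\mp2i\,\text{Im}(e_2).$$
Conjugation on $\mathcal L$ identifies the cokernels and reverses the orientation.
\end{proof}

\subsection{Degeneration}

\begin{Proposition}\label{deg}
There are numbers $\kappa_k(\mu)$, independent of $(C,\theta)$, for which
$$\Lan\prod_{i=1}^n\tau_{k_i}(\pt)\Ran_d^{C,\theta}=\sum_{\mu^1,\ldots,\mu^n\ \text{\rm odd}}H_d^{C,\theta}(\mu^1,\ldots,\mu^n)\prod_{i=1}^n\kappa_{k_i}(\mu^i).$$
\end{Proposition}

\begin{proof}
Let $\Delta$ be a disk. Blow up $C\times\Delta$ at $n$ points of the central fiber, and make a base change of order 2. The result has $n$ singularities of type $A_1$. Let $\mathcal C\to\Delta$ be the associated nonsingular orbifold. Its central fiber consists of $C$ and $n$ rational tails $P_i$, attached at nodes with stabilizer $\Z/2$. The line bundle
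$$\theta_{\mathcal C}=\theta\big(\textstyle\sum P_i\big)$$
is a square root of $\omega_{\mathcal C/\Delta}$ on which the stabilizers act by $-1$.

Consider the moduli space of twisted stable maps to expansions of the fibers \cite{AF}, with the nodes expanded independently. Let $N=f^*\theta_{\mathcal C}$, and let $\varphi$ be the logarithmic differential. The pairing is nondegenerate on sections as before. So $\mathsf e(N)$ is defined on the whole family, and we may compute on the central fiber. We specialize the $i^{th}$ point class to $P_i$.

By \cite{AF}, the virtual class of the central fiber is a sum over the profiles $\mu^i$ above the nodes and the splittings of the genus. Each term is the pull-back of a product of relative virtual classes for $C,P_1,\ldots,P_n$ to the finite \'etale cover which parameterizes the gluings. Its multiplicity is a product over $i$ of factors depending only on $\mu^i$.

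At a node of the domain with contact order $a$ on coarse curves, the generator of the stabilizer acts on $N$ by $(-1)^a$. Suppose some $a$ is even. Composing the gluing there with a generator of the stabilizer of the target node is a deck transformation. It preserves the virtual class and the insertions, and it replaces $N$ by $N^-$. The term vanishes by Lemma \ref{flip}.

If all contact orders are odd, sections of $N$ vanish at the glued nodes. Then $R\pi_*N$ and the pairing split, and $\mathsf e(N)$ is a product. The tail $P_i$ contributes a number depending only on $k_i$ and $\mu^i$.

On $C$ there are no insertions. The relative moduli space has virtual dimension $\mathsf b$, the number of further branch points required by Riemann-Hurwitz. The push-forward of $N$ to the coarse domain is $f^*\theta$ twisted by $(a-1)/2$ times each contact point. It has Euler characteristic $-\mathsf b/2$. Hence the integral vanishes unless $\mathsf b=0$. In that case, the maps are the Hurwitz covers, $N$ is the induced theta characteristic, and $\mathsf e(N)$ is its sign.
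\end{proof}

\begin{proof}[Proof of Theorem \ref{gw}]
By Proposition \ref{deg} and \eqref{gun}, formula \eqref{local} holds for all $(C,\theta)$ with $\mathbf p_k$ replaced by
$$\mathbf q_k=\sum_\mu\kappa_k(\mu)\,\mathbf f_\mu.$$
For $\mathbb P^1$, both formulas hold. The sequences $(\mathbf p_k(\lambda))_k$ are distinct for distinct $\lambda$, and the weights are positive. By linear independence of characters, there is a permutation $\lambda\mapsto\hat\lambda$ of the strict partitions of $d$ with
$$\mathbf q_k(\lambda)=\mathbf p_k(\hat\lambda),\qquad w_\lambda=w_{\hat\lambda}.$$
Since $w_\lambda$ is $2^{d-\ell(\lambda)}$ times a rational square, the permutation preserves the parity of the length. Formula \eqref{local} follows.
\end{proof}

\section{Large rank}\label{limit}

\subsection{The two edges}
In Corollary \ref{dform}, the term indexed by the sets $J_\alpha$ belongs to the class
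$$b=\sum_\alpha C_\alpha\sum_{j\in J_\alpha}\frac r\pi\sin\frac{\pi j}{r}.$$
If $b$ lies in the ball around $\beta$, then $H\cdot b$ is bounded. Since
$$\frac r\pi\sin\frac{\pi j}r\geq\frac2\pi\min(j,r-j),$$
every element of $J_\alpha$ is within a bounded distance of $0$ or $r$. For large $r$, we can write uniquely
$$J_\alpha=\{j:j\in\lambda^\alpha\}\cup\{r-j:j\in\mu^\alpha\}$$
for strict partitions $\lambda^\alpha$ and $\mu^\alpha$ of bounded size. Let
$$\beta_+=\sum|\lambda^\alpha|\,C_\alpha,\qquad\beta_-=\sum|\mu^\alpha|\,C_\alpha.$$
Then $b=\beta_++\beta_-+O(r^{-2})$. For large $r$, the terms which contribute to $\langle\ \rangle^{Don}_{r,\beta}$ are therefore exactly those with $\beta_++\beta_-=\beta$.

By Theorem \ref{gw}, the same pairs of tuples index the terms of $\langle\ \rangle^{GW}_\beta$. The signs $\varepsilon_\alpha^{\ell(\lambda^\alpha)+\ell(\mu^\alpha)}$ agree, and so do the phases
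$$e^{2\pi i\,c_1\cdot(\beta_+-\beta_-)/r}.$$
It remains to compare the weights and the insertions.

\subsection{Weights}
Let $a=\pi/2r$, so $u^2=2a^2$. Cancellation in the product defining $\mathsf V_J$ gives
\begin{gather*}
\mathsf V_{\{j\}}=\mathsf V_{\{r-j\}}=\frac{s_{2j}\ \prod_{k=1}^{j-1}s_k\ \prod_{k=1}^js_k}{\prod_{k=-j}^{j-1}\cos(ak)},\\
\mathsf V_J=\prod_{j\in J}\mathsf V_{\{j\}}\prod_{\substack{j,k\in J\\ j<k}}\Big(\frac{s_{k+j}}{s_{k-j}}\Big)^2.
\end{gather*}
Let $\mathcal S(x)=\log(\sin x/x)$, and define
\begin{align*}
\mathsf A(j)&=\sum_{k=-j}^{j-1}\big(\mathcal S(ak)-\log\cos(ak)\big),\\
\mathsf B(j,k)&=\mathcal S(a(j+k))-\mathcal S(a(j-k)),\\
\mathsf B'(j,k)&=\log\cos(a(j-k))-\log\cos(a(j+k)).
\end{align*}
The leading term of $\mathsf V_{\{j\}}$ is $2(j!)^2a^{2j}=u^{2j}/w_{(j)}$. For the set $J$ attached to $\lambda$ and $\mu$, we obtain the exact formula
\begin{equation}\label{weights}
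\mathsf V_J=\frac{u^{2|\lambda|+2|\mu|}}{w_\lambda\,w_\mu}\ e^{\mathcal W(\lambda,\mu)},
\end{equation}
where
\begin{multline*}
\mathcal W(\lambda,\mu)=\sum_{j\in\lambda}\mathsf A(j)+\sum_{j\in\mu}\mathsf A(j)\\
+\sum_{j,k\in\lambda}\mathsf B(j,k)+\sum_{j,k\in\mu}\mathsf B(j,k)+2\sum_{j\in\lambda,\,k\in\mu}\mathsf B'(j,k).
\end{multline*}
The diagonal terms $\mathsf B(j,j)$ come from the factors $s_{2j}$.

The functions $\mathsf A$, $\mathsf B$, $\mathsf B'$ are power series in $u^2$ without constant term. Their coefficients are rational polynomials which are odd in each variable. For $\mathsf A$, this holds because $\sum_{k=-j}^{j-1}k^{2n}$ is an odd polynomial in $j$. Hence, at each order in $u$, $\mathcal W$ is a finite sum of linear and quadratic terms in the $\mathbf p_k(\lambda)$ and $\mathbf p_k(\mu)$.

In Theorem \ref{gw}, the insertions $\tau_k(K)$ and $\sum_a\tau_k(\gamma_a)\tau_l(\gamma^a)$ multiply a term by
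$$\sum_\alpha C_\alpha^2\,\mathbf p_k(\lambda^\alpha)\qquad\text{and}\qquad\sum_\alpha C_\alpha^2\,\mathbf p_k(\lambda^\alpha)\,\mathbf p_l(\lambda^\alpha),$$
since the curves $C_\alpha$ are disjoint. The same holds when the two descendents lie on different copies of $S$. The coefficients of $\mathcal W$ thus define series $a_k$ and $b_{kl}^{\epsilon\delta}$, independent of $S$, for which $\mathsf W$ multiplies each term by
$$\sum_\alpha C_\alpha^2\,\mathcal W(\lambda^\alpha,\mu^\alpha).$$

\subsection{Proof of Theorems \ref{main} and \ref{allorders}}
We have $2\sin\phi_j=\sqrt8\,uj\,(1+O(u^2))$. By \eqref{sval},
\begin{align*}
u^{-2k-1}\,\mathsf s_k^+(j)&=\frac{k!}{(-2)^k(2k+1)!}\,j^{2k+1}+O(u^2),\\
u^{-2k-1}\,\mathsf s_k^+(r-j)&=O(u^2).
\end{align*}
Both are series in $u^2$ whose coefficients are odd rational polynomials in $j$. For $\mathsf s^-_k$, the two lines are exchanged. Summing over $J$ expresses $u^{-2k-1}\sum_{j\in J}\mathsf s_k^\epsilon(j)$ linearly in the $\mathbf p_l(\lambda)$ and $\mathbf p_l(\mu)$. The correction terms define the series $c_{kl}^{\epsilon\delta}$. On corresponding terms, $\sigma_k^\epsilon(D)$ then acts as $u^{2k+1}\,\widetilde\tau_k^{\,\epsilon}(D)$.

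By \eqref{weights}, the total power of $u$ in a term is
$$\sum_\alpha2C_\alpha^2\big(|\lambda^\alpha|+|\mu^\alpha|\big)+\sum_i(2k_i+1)=2K\cdot\beta+\sum_i(2k_i+1),$$
which equals $2g-2+n$ by \eqref{genus}. Corollary \ref{dform} and Theorem \ref{gw} now give the equality of Theorem \ref{allorders} term by term. For fixed $\beta$ there are finitely many terms. Apart from its phase and this power of $u$, each is analytic near $u=0$, so the series converges for large $r$.

Theorem \ref{main} is the leading order. The error is uniform in $c_1$ because $c_1$ enters only through the phases. \qed

\begin{thebibliography}{99}

\bibitem{AF} D. Abramovich and B. Fantechi, {\em Orbifold techniques in degeneration formulas}, Ann. Sc. Norm. Super. Pisa {\bf 16} (2016).

\bibitem{CSW} F. Cachazo, N. Seiberg, and E. Witten, {\em Chiral rings and phases of supersymmetric gauge theories}, JHEP (2003).

\bibitem{CKL} H.-L. Chang, Y.-H. Kiem, and J. Li, {\em Torus localization and wall crossing for cosection localized virtual cycles}, Adv. Math. {\bf 308} (2017).

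\bibitem{DS} M. Douglas and S. Shenker, {\em Dynamics of $SU(N)$ supersymmetric gauge theory}, Nucl. Phys. B {\bf 447} (1995).

\bibitem{EGL} G. Ellingsrud, L. G\"ottsche, and M. Lehn, {\em On the cobordism class of the Hilbert scheme of a surface}, J. Alg. Geom. {\bf 10} (2001).

\bibitem{GKLS} A. Giacchetto, R. Kramer, D. Lewa\'nski, and A. Sauvaget, {\em The spin Gromov-Witten/Hurwitz correspondence for $\mathbb P^1$}, arXiv:2208.03259.

\bibitem{Go} L. G\"ottsche, {\em Blowup formulas for Segre and Verlinde numbers of surfaces and higher rank Donaldson invariants}, arXiv:2109.13144.

\bibitem{GK1} L. G\"ottsche and M. Kool, {\em Virtual refinements of the Vafa-Witten formula}, Comm. Math. Phys. {\bf 376} (2020).

\bibitem{GK2} L. G\"ottsche and M. Kool, {\em Virtual Segre and Verlinde numbers of projective surfaces}, arXiv:2007.11631.

\bibitem{GNY} L. G\"ottsche, H. Nakajima, and K. Yoshioka, {\em Donaldson = Seiberg-Witten from Mochizuki's formula and instanton counting}, Publ. RIMS {\bf 47} (2011).

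\bibitem{GT} D. Gross and W. Taylor, {\em Two-dimensional QCD is a string theory}, Nucl. Phys. B {\bf 400} (1993).

\bibitem{Gun} S. Gunningham, {\em Spin Hurwitz numbers and topological quantum field theory}, Geom. Topol. {\bf 20} (2016).

\bibitem{HL} D. Huybrechts and M. Lehn, {\em The geometry of moduli spaces of sheaves}, second edition, Cambridge, 2010.

\bibitem{Joy} D. Joyce, {\em Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.

\bibitem{KL1} Y.-H. Kiem and J. Li, {\em Localizing virtual cycles by cosections}, J. Amer. Math. Soc. {\bf 26} (2013).

\bibitem{KL2} Y.-H. Kiem and J. Li, {\em Low degree GW invariants of spin surfaces}, Pure Appl. Math. Q. {\bf 7} (2011); {\em Low degree GW invariants of surfaces II}, Sci. China Math. {\bf 54} (2011).

\bibitem{Lee} J. Lee, {\em A square root of Hurwitz numbers}, Manuscripta Math. {\bf 162} (2020).

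\bibitem{LP1} J. Lee and T. Parker, {\em A structure theorem for the Gromov-Witten invariants of K\"ahler surfaces}, J. Diff. Geom. {\bf 77} (2007).

\bibitem{LP2} J. Lee and T. Parker, {\em An obstruction bundle relating Gromov-Witten invariants of curves and K\"ahler surfaces}, Amer. J. Math. {\bf 134} (2012).

\bibitem{MM} M. Mari\~no and G. Moore, {\em The Donaldson-Witten function for gauge groups of rank larger than one}, Comm. Math. Phys. {\bf 199} (1998).

\bibitem{MP} D. Maulik and R. Pandharipande, {\em New calculations in Gromov-Witten theory}, Pure Appl. Math. Q. {\bf 4} (2008).

\bibitem{Moc} T. Mochizuki, {\em Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. {\bf 1972}, Springer, 2009. See also arXiv:math/0210211.

\bibitem{Moo} G. Moore, {\em 2D Yang-Mills theory and topological field theory}, arXiv:hep-th/9409044.

\bibitem{Nek} N. Nekrasov, {\em BPS/CFT correspondence: non-perturbative Dyson-Schwinger equations and $qq$-characters}, JHEP (2016).

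\bibitem{OV} H. Ooguri and C. Vafa, {\em All loop $N=2$ string amplitudes}, arXiv:hep-th/9505183.

\bibitem{OP} D. Oprea and R. Pandharipande, {\em Quot schemes of curves and surfaces: virtual classes, integrals, Euler characteristics}, Geom. Topol. {\bf 25} (2021).

\bibitem{Pol} A. Polishchuk, {\em Witten's top Chern class on the moduli space of higher spin curves}, in Frobenius manifolds, Vieweg, 2004.

\end{thebibliography}

\end{document}
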